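\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\lk}{\langle k\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{The Sharp Sobolev Threshold for Well-posedness\\ of the Kinetic DNLS on $\T$}
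\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the kinetic derivative nonlinear Schr\"odinger equation
\[ \p_tu-i\p_x^2u=\alpha\p_x(|u|^2u)+\beta\p_x[H(|u|^2)u],\qquad t>0,\ x\in\T, \]
with $\alpha\in\R$, $\beta<0$ and the Hilbert transform $H$. Kishimoto and Tsutsumi proved its global well-posedness in $H^s(\T)$ for $s>1/4$, while scaling suggests the threshold $s=0$.

We show that the Cauchy problem is well-posed if and only if $s\ge1/4$. At $s=1/4$ it is globally well-posed for data of any size. For each $s<1/4$, a dense set of data in $H^s(\T)$ admits two different global solutions. Both are continuous in $H^s$, smooth for $t>0$, and limits of smooth solutions. They are obtained by alternating a sideband instability with a six-wave resonance over infinitely many frequency scales.
\end{abstract}

\section{Introduction}

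This paper concerns the Cauchy problem for the \emph{kinetic derivative nonlinear Schr\"odinger equation} (KDNLS) on $\T=\R/2\pi\Z$:
\begin{alignat}{2}
\p_tu-i\p_x^2u&=\alpha\p_x(|u|^2u)+\beta\p_x[H(|u|^2)u],&\qquad& t>0,\ x\in\T,\label{kdnls}\\
u(0,x)&=\phi(x),&&x\in\T.\label{ic}
\end{alignat}
Here $H$ is the multiplier with symbol $-i\sgn k$, and $\alpha\in\R$, $\beta<0$ are fixed throughout. The equation describes Alfv\'en waves that lose energy to resonant ions \cite{MW}. Accordingly, with $D_x=|\p_x|$, smooth solutions obey
\begin{equation}\label{L2law}
\|u(t)\|_{L^2}^2+|\beta|\int_0^t\big\|D_x^{1/2}(|u(t')|^2)\big\|_{L^2}^2\,dt'=\|\phi\|_{L^2}^2 .
\end{equation}
The scaling-critical space is $L^2$.

Let us review what is known. Kishimoto and Tsutsumi \cite{KT1} found a first-order parabolic term in the resonant part of the nonlinearity, and used it to prove local and global well-posedness for small data in $H^s(\T)$, $s>1/2$. In \cite{KT2} they introduced a frequency-localized gauge transformation and obtained global well-posedness for all data when $s>1/4$; the continuity at the origin comes from their short-time estimate \cite{KT3}. To our knowledge this is the best result so far. For the problem on $\R$, see Kishimoto and Lee \cite{KL}. When $\beta=0$, \eqref{kdnls} is the integrable derivative NLS, which Killip, Ntekoume and Vi\c{s}an \cite{KNV} showed to be globally well-posed in $H^{1/6}(\T)$ for $|\alpha|\|\phi\|_{L^2}^2<4\pi$. One might therefore expect the dissipative equation to be well-posed below $H^{1/4}$ as well. We shall see that the range of \cite{KT2} can be enlarged by exactly one point.

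Our first result is the endpoint theorem. Put $L=\p_t-i\p_x^2$ and, for a compact interval $I$,
\[ X^s(I)=\{u\in C(I;H^s)\cap L^2(I;H^{s+\frac12})\mid Lu\in L^2(I;H^{s-\frac12})\}, \]
with the sum of the three natural norms.

\begin{thm}\label{thm:wp}
The problem \eqref{kdnls}--\eqref{ic} is globally well-posed in $H^{1/4}(\T)$, in the following sense.
\begin{enumerate}
\item[(i)] Existence: For every $\phi\in H^{1/4}$ there is a global solution that belongs to $X^{1/4}([0,T])$ for all $T>0$ and is smooth for $t>0$.
\item[(ii)] Uniqueness: There is at most one solution in $X^{1/4}([0,T])$. In particular, there is at most one in $C([0,T];H^{3/4})$.
\item[(iii)] Continuity: The solution map $H^{1/4}\to C([0,T];H^{1/4})$ is continuous for all $T>0$, and real analytic on $H^{1/4}\setminus\{0\}$.
\end{enumerate}
\end{thm}

The main observation is that the spaces $X^s$ carry periodic versions of the local smoothing estimate and of the maximal function estimate of Kenig and Ruiz \cite{KR}. The cubic term can then be estimated as in the $H^{1/4}(\R)$ theory of Kenig, Ponce and Vega \cite{KPV} for the modified KdV equation. For large data we linearize around a smooth approximation of $\phi$ and use a time-independent form of the gauge of \cite{KT2}. Near the origin we follow the scheme of \cite{KT3}, which combines frequency-dependent time intervals (see \cite{IKT}) with a modified energy that respects the sign of the dissipation.

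Our second result shows that nothing more is true.

\begin{thm}\label{thm:ill}
Let $0<s<1/4$. For every $\phi$ in a dense subset of $H^s(\T)$, the problem \eqref{kdnls}--\eqref{ic} has two solutions
\[ u,\ \tilde u\in C([0,\infty);H^s(\T))\cap C^\infty((0,\infty)\times\T) \]
with the following properties.
\begin{enumerate}
\item[(i)] Both satisfy \eqref{L2law} for all $t\ge0$.
\item[(ii)] $u(t)\ne\tilde u(t)$ for all sufficiently small $t>0$.
\item[(iii)] Each of them is the limit, in $C([0,T];H^s)$ for every $T>0$, of solutions that are smooth on $[0,\infty)\times\T$.
\end{enumerate}
\end{thm}

By (i), the cubic terms are integrable up to $t=0$, so these are solutions in the ordinary distributional sense. Together with \cite{KT2} and the density of $H^{1/8}$ in $H^s$ for $s\le0$, the two theorems give:

\begin{cor}
Let $s\in\R$ and $T>0$. The solution map for smooth data extends continuously to a map $H^s(\T)\to C([0,T];H^s(\T))$ if and only if $s\ge1/4$. If $s<1/4$, it has no continuous extension to any nonempty open subset of $H^s(\T)$, even with values in $\mathcal D'((0,T)\times\T)$.
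\end{cor}

We explain the mechanism behind Theorem~\ref{thm:ill}. If only the resonant part of the nonlocal term is kept, the equation reads
\[ \p_t\hat u(k)+ik^2\hat u(k)=|\beta|k\sum_{k'}\sgn(k'-k)|\hat u(k')|^2\,\hat u(k). \]
A mode $k>0$ is damped by the mass below it, which is the smoothing effect of \cite{KT1}. It is also \emph{amplified} by the mass above it. Place on a smooth background a packet (the pump) of frequency about $N$, height $C\sqrt{\log N}$ and width slightly more than $N^{-1/2}$. The pump is small in $H^s$ for $s<1/4$, and it dies out in a time of about $1/N$. During this time it multiplies a weak wave of slightly lower frequency (the signal) by an arbitrarily large power of $N$.

The signal dies out as well, so it has to be transferred to low frequencies first. There are no nontrivial four-wave resonances, but there are six-wave resonances near
\[ 1+1+4=3+3+0,\qquad 1^2+1^2+4^2=3^2+3^2+0^2 . \]
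The coefficient of this interaction turns out to be $i\beta(\alpha+i\beta)$, which vanishes only in the integrable case. With four auxiliary waves, the signal can be converted into any prescribed small change of the background with mean zero. Thus two nearby smooth states can be reached from two much closer ones. We repeat this step infinitely often, backward in time.

Lacunary data in which each scale acts on the one below were used by Coiculescu and Palasek \cite{CP} to obtain non-unique Navier--Stokes solutions that are smooth for $t>0$. Our construction shares this architecture, although the mechanism at each scale is different. The use of approximate solutions of very high order to outrun an exponential instability is due to Grenier \cite{Gr}. For multiphase expansions and instability of periodic NLS, see \cite{CCT,CDS}.

\begin{rem}
Several questions remain open. We do not know whether uniqueness holds in $C([0,T];H^s)$ without an auxiliary space for $1/4\le s<3/4$. For $0\le s<1/4$, we do not address existence for every datum or uniqueness for generic data.
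\end{rem}

Sections~\ref{sec:prel} and~\ref{sec:nonlin} contain the linear and nonlinear estimates, and Theorem~\ref{thm:wp} is proved in Section~\ref{sec:wp}. In Section~\ref{sec:ill} we reduce Theorem~\ref{thm:ill} to a proposition about a single frequency scale, whose proof occupies Sections~\ref{sec:wkb} and~\ref{sec:control}.

\section{Preliminaries}\label{sec:prel}

\subsection{Formulation of the problem}

Set $\gamma=-\beta>0$, $z=\alpha+i\gamma$ and $A=\alpha+\beta H$. The operator $A$ preserves real functions. Its symbol $\hat A(k)=\alpha+i\gamma\sgn k$ equals $z$ for $k>0$ and $\bar z$ for $k<0$. The equation and its linearized nonlinearity at $\psi$ are
\[ Lu=\p_xF(u),\quad F(u)=A(|u|^2)u,\qquad \cB_\psi v=\p_x\big[A(|\psi|^2)v+2\psi A\re(\bar\psi v)\big]. \]
The mean of a solution is conserved. Integration by parts gives, with $\rho=2\re(\bar\psi v)$,
\begin{equation}\label{linid}
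2\re\int\bar v\,\cB_\psi v=\int|v|^2\p_xA(|\psi|^2)+2\int\re(\bar v\p_x\psi)A\rho-\gamma\|D_x^{1/2}\rho\|_{L^2}^2 .
\end{equation}
We shall use the following result.

\begin{thm}[{\cite[Theorem 1.2, Corollary 1.3]{KT2}}]\label{thm:KT}
Let $s>1/4$. For each $\phi\in H^s(\T)$ there is a solution in $C([0,\infty);H^s)$ that is smooth for $t>0$. It depends continuously on $\phi$ in $C([0,T];H^s)$ for every $T>0$.
\end{thm}

\subsection{Function spaces}

Let $\tilde u(\tau,k)$ be the space-time Fourier transform, and put
\[ \sigma(\tau,k)=\big\langle(\tau+k^2)/\lk\big\rangle,\qquad \|u\|_{X^s}=\|\lk^{s+\frac12}\sigma\tilde u\|_{L^2_{\tau,k}} . \]
Extend $u\in X^s(I)$ beyond each endpoint $t_0$ of $I$ by $e^{i(t-t_0)\p_x^2-|t-t_0|\langle D_x\rangle}u(t_0)$. The extension satisfies $\|u\|_{X^s}\lesssim\|u\|_{X^s(I)}$, uniformly in $I$.

\subsection{Linear estimates}

\begin{lem}\label{lem:kato}
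We have $\|u\|_{L^\infty_xL^2_t}\lesssim\|u\|_{X^{-1/2}}$ and $\|u\|_{L^4_xL^\infty_t}\lesssim\|u\|_{X^{1/4}}$.
\end{lem}

\begin{proof}
Since $|\tau+k^2|\ge|k|\,\big||k|-|\tau|^{1/2}\big|$, we have $\sup_\tau\sum_k\sigma^{-2}<\infty$. The first bound follows by Plancherel in $t$ and Cauchy--Schwarz in $k$.

For the second, the inverse Fourier transform of $\lk^{-3/2}\sigma^{-2}$ is a constant multiple of
\[ K(t,x)=\sum_k\lk^{-1/2}e^{-\lk|t|}e^{i(kx-k^2t)} . \]
By the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality, it suffices to show $|K(t,x)|\lesssim|x|^{-1/2}$ for $0<|x|\le\pi$. By summation by parts, the dyadic block $n\le\pm k<2n$ contributes $O(n^{-1/2}e^{-n|t|}\Sigma_n)$, where $\Sigma_n$ is the maximum of $|\sum e^{i(kx-k^2t)}|$ over its subintervals. We use the first and second derivative tests \cite[Theorems 2.1, 2.2]{GK}. If $8n|t|\le|x|$, the first gives $\Sigma_n\lesssim\min(n,|x|^{-1})$. Otherwise the second gives $\Sigma_n\lesssim|t|^{-1/2}(1+n|t|)$, and the block contributes $O((n|t|)^{-1/2})$. In both ranges the sum over dyadic $n$ is $O(|x|^{-1/2})$.
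\end{proof}

We abbreviate $X_T=X^{1/4}([0,T])$. In the next lemma only $T_0$ depends on the higher norms of $\psi$.

\begin{lem}\label{lem:lin}
Let $\psi$ be smooth, $\|\psi\|_{H^{1/4}}\le R$ and $\|\psi\|_{L^2}\ge1/R$. There are $C_R\ge1$ and $T_0(\psi)>0$ such that, for $T\le T_0$, the problem $Lv-\cB_\psi v=f$, $v(0)=v_0$ has a unique solution in $X_T$, and
\begin{equation}\label{linest}
\|v\|_{X_T}\le C_R\big(\|v_0\|_{H^{1/4}}+\|f\|_{L^2_TH^{-1/4}}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\varrho=|\psi|^2$ and let $\mu$ be its mean. Note that $\|\varrho\|_{L^2}\lesssim R^2$. By the method of continuity, it suffices to prove \eqref{linest} a priori for $v\in X_T$, with $\cB_\psi$ replaced by $\cB=\vartheta\cB_\psi-(1-\vartheta)\gamma\mu D_x$, uniformly in $\vartheta\in[0,1]$.

Write $O(v)$ for the image of $v$ under an operator that is bounded on $H^{1/4}$ with norm at most $C_\psi$. Let $P_+$, $P_-$ project to $k\ge0$, $k<0$. Their commutators with smooth functions are smoothing, so
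\begin{gather*}
\cB v=\sum_\pm b_\pm\p_xP_\pm v+\vartheta\psi^2A\p_x\bar v+O(v),\\
b_\pm=\vartheta\big(A\varrho+(\alpha\pm i\gamma)\varrho\big)\pm i(1-\vartheta)\gamma\mu .
\end{gather*}
The mean of $b_\pm$ is $b_\pm^0=2\vartheta\alpha\mu\pm i\gamma\mu$. Let $K=\frac{\vartheta}{2i}\psi^2A\p_x^{-1}P_{|k|>n}$, with $n$ so large that $K$ has norm at most $1/2$ on $H^r$, $|r|\le1$. Then
\[ L(K\bar v)=K\overline{Lv}-2iK\p_x^2\bar v+O(v)=K\bar f-\vartheta\psi^2A\p_x\bar v+O(v). \]
Put $\theta_\pm=\frac1{2i}\p_x^{-1}(b_\pm-b_\pm^0)$ and $w_\pm=e^{\theta_\pm}P_\pm(v+K\bar v)$. We obtain
\[ Lw_\pm-2\vartheta\alpha\mu\p_xw_\pm+\gamma\mu\langle D_x\rangle w_\pm=e^{\theta_\pm}P_\pm(f+K\bar f)+O(v). \]
The functions $e^{\theta_\pm}$, $e^{-\theta_\pm}$ have $H^1$ norm at most $C_R$, and so are multipliers of $H^r$ for $|r|\le1$. The energy inequality for this constant-coefficient equation, together with the equation itself, yields
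\[ \|w_\pm\|_{X_T}\le C_R\big(\|v_0\|_{H^{1/4}}+\|f\|_{L^2_TH^{-1/4}}\big)+C_\psi T^{1/2}\|v\|_{X_T}. \]
As $v+K\bar v=\sum_\pm e^{-\theta_\pm}w_\pm$, the same bound holds for $v$ in $L^\infty_TH^{1/4}\cap L^2_TH^{3/4}$.

It remains to bound $Lv=\cB v+f$. Since $\p_xP_\pm v=e^{-\theta_\pm}\p_xw_\pm+O(v)$, the function $\cB v$ is, up to $O(v)$, a sum of terms $g\p_xw_\pm$ and $g\p_x\bar w_\pm$ with $g$ smooth and $\|g\|_{L^2}\le C_R$. Commuting $g$ with $\langle D_x\rangle^{-1/4}$, we bound their $L^2_TH^{-1/4}$ norms by
\[ C\|g\|_{L^2}\|\langle D_x\rangle^{-1/4}\p_xw_\pm\|_{L^\infty_xL^2_T}+C_\psi T^{1/2}\|v\|_{X_T}. \]
The first term is at most $C_R\|w_\pm\|_{X_T}$ by Lemma~\ref{lem:kato}. Taking $T$ small gives \eqref{linest}.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlin}

Let $\cM$ denote any operator of the form
\[ \cM(u_1,u_2,u_3)=\sum m(k_1,k_2,k_3)\hat u_1(k_1)\overline{\hat u_2(k_2)}\hat u_3(k_3)e^{i(k_1-k_2+k_3)x},\qquad|m|\lesssim1, \]
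and write $\cM(u)=\cM(u,u,u)$. The map $F$ is of this form.

\begin{lem}\label{lem:tri}
Uniformly in $I$, and for each $j\in\{1,2,3\}$,
\begin{align}
\|\cM(u_1,u_2,u_3)\|_{L^2(I\times\T)}&\lesssim\|u_j\|_{X^{-1/2}(I)}\prod_{l\ne j}\|u_l\|_{X^{1/4}(I)},\label{tri0}\\
\|\cM(u_1,u_2,u_3)\|_{L^2(I;H^{3/4})}&\lesssim\prod_l\|u_l\|_{X^{1/4}(I)}.\label{tri1}
\end{align}
\end{lem}

\begin{proof}
Extend the functions to all times. The $X^s$ norms depend only on $|\tilde u_l|$, so we may assume $\tilde u_l\ge0$ and $m=1$. Placing $u_j$ in $L^\infty_xL^2_t$ and the other factors in $L^4_xL^\infty_t$ proves \eqref{tri0}. Then \eqref{tri1} follows from $\langle k_1-k_2+k_3\rangle^{3/4}\le\sum_j\langle k_j\rangle^{3/4}$.
\end{proof}

The next proposition is the endpoint case of \cite[Theorem 1.1]{KT3} on $\T$.

\begin{prop}\label{prop:small}
If $u$ is a smooth solution on $[0,1]$ and $\|u(0)\|_{H^{1/4}}$ is sufficiently small, then $\|u\|_{L^\infty([0,1];H^{1/4})}\lesssim\|u(0)\|_{H^{1/4}}$.
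\end{prop}

\begin{proof}
For dyadic $N\ge1$ let $u_{\le N}=P_{|k|\le N}u$ and $u_N=P_Nu=u_{\le N}-u_{\le N/2}$, where $u_{\le1/2}=0$. For $T\le1$ put
\[ E=\|u\|_{L^\infty_TH^{1/4}},\qquad G=\sup_N\ \sup_{I\subset[0,T],\,|I|\le1/N}\|u_{\le N}\|_{X^{1/4}(I)} . \]
Then $E\le G$, $G$ is continuous in $T$, and $G\to\|u(0)\|_{H^{1/4}}$ as $T\to0$. It suffices to prove $G\lesssim\|u(0)\|_{H^{1/4}}$ under the assumption that $G$ is small.

\smallskip\noindent\textbf{Short-time estimates.}
The function $\cM_N=\cM(u_{\le N})-\cM(u_{\le N/2})$ has frequencies $|k|\le3N$. By \eqref{tri0},
\begin{equation}\label{MN}
\|\cM_N\|_{L^2(I\times\T)}\lesssim G^2\|u_N\|_{X^{-1/2}(I)}\lesssim N^{-3/4}G^3\qquad(|I|\le1/N).
\end{equation}
Write $F(u)=F(u_{\le N})+\sum_{N'>N}F_{N'}$ and cut $I$ into $N'/N$ pieces. With \eqref{tri1} we get
\[ \|P_{|k|\le N}F(u)\|_{L^2(I;H^{3/4})}\lesssim G^3+N^{3/4}\sum_{N'>N}(N'/N)^{1/2}N'^{-3/4}G^3\lesssim G^3 . \]
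Hence $G\lesssim E+G^3$, that is, $G\lesssim E$.

If $|I|=1/N$, the fundamental theorem of calculus for $\|u_N(t)\|_{L^2}^2$ gives
\[ \|u_N\|_{X^{-1/2}(I)}\lesssim\|u_N\|_{L^2(I\times\T)}+\|P_NF(u)\|_{L^2(I\times\T)} . \]
Divide $[0,T]$ into such intervals and at most one shorter interval. By \eqref{MN},
\[ N^{1/4}\|\cM_N\|_{L^2_TL^2}\lesssim G^2\big(\|u_N\|_{L^2_TH^{1/4}}+\|P_NF(u)\|_{L^2_TH^{1/4}}+N^{-1/2}G\big). \]
In view of the frequency supports, $\|\cM(u)\|_{L^2_TH^{1/4}}\lesssim G^2(G+\|F(u)\|_{L^2_TH^{1/4}})$. Applying this first to $\cM=F$, we conclude that
\begin{equation}\label{Mglobal}
\|\cM(u)\|_{L^2_TH^{1/4}}\lesssim G^3 .
\end{equation}

\noindent\textbf{Energy estimate.}
Let $h(k)=k\lk^{1/2}$ and
\[ b(k,k')=\int_0^1h'(k'+\vartheta(k-k'))\,d\vartheta\sim(\lk+\langle k'\rangle)^{1/2}. \]
On the set $k_1-k_2+k_3-k_4=0$ write $l=k_1-k_2$, $d=k_4-k_1$, $n=\max_j\langle k_j\rangle$, $b=b(k_1,k_2)$, $b'=b(k_1+d,k_2+d)$ and $\mathbf u=\hat u(k_1)\overline{\hat u(k_2)}\hat u(k_3)\overline{\hat u(k_4)}$. Using the equation and then symmetrizing, we find
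\begin{gather*}
\frac d{dt}\sum\lk^{1/2}|\hat u(k)|^2=\sum(i\alpha l-\gamma|l|)b'\mathbf u=-\gamma\sum|l|\sqrt{bb'}\,\mathbf u+\sum m_4\mathbf u,\\
2m_4=i\alpha l(b'-b)-\gamma|l|(\sqrt b-\sqrt{b'})^2 .
\end{gather*}
For fixed $l$, the sum of $\sqrt{bb'}\,\mathbf u$ is a squared modulus. So the first term on the right is nonpositive.

Next, $|b-b'|\lesssim|d|n^{-1/2}$. This is clear if $|d|\ge n/4$, and otherwise it follows by integrating $|h''(k)|\lesssim\lk^{-1/2}$. Thus $|m_4|\lesssim|ld|n^{-1/2}$. Since $\Omega=k_1^2-k_2^2+k_3^2-k_4^2=-2ld$, the functional $Q=\sum_{\Omega\ne0}m_4\mathbf u/(i\Omega)$ has symbol $O(n^{-1/2})$. In particular $|Q|\lesssim E^4$, because $H^{1/4}\subset L^4$. Its time derivative is $-\sum m_4\mathbf u$ plus four sextic terms. Each of these is bounded by $\|F(u)\|_{H^{1/4}}\|\cM(u)\|_{H^{1/4}}$ for some $\cM$. By \eqref{Mglobal},
\[ G^2\lesssim E^2\lesssim\|u(0)\|_{H^{1/4}}^2+G^4+G^6, \]
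and the claim follows.
\end{proof}

For Theorem~\ref{thm:ill} we also need a stability estimate. Put
\[ \Upsilon(u)=\|\p_xA(|u|^2)\|_{L^\infty}+\|u\|_{L^\infty}\|\p_xu\|_{L^\infty}. \]

\begin{lem}\label{lem:stab}
Let $N$ be large and $T\le1$. Let $u^a$ be smooth on $[0,T]\times\T$ with $\sum_k\lk^3|\hat u^a(t,k)|\le N^4$, and put $f=Lu^a-\p_xF(u^a)$. Every smooth solution $u$ satisfies
\[ \|u-u^a\|_{L^\infty_TH^2}\le CN^{20}e^{C\int_0^T\Upsilon(u^a)dt}\big(\|u(0)-u^a(0)\|_{H^2}+\|f\|_{L^1_TH^2}\big), \]
provided that the right side is less than $N^{-30}$.
\end{lem}

\begin{proof}
Let $w=u-u^a$. As long as $\|w\|_{H^2}\le N^{-30}$, we have $\Upsilon(u)\le\Upsilon(u^a)+1$. For $j=0,1,2$ the Leibniz rule gives $L\p_x^jw=\cB_u\p_x^jw+r_j-\p_x^jf$, where
\[ \|r_j\|_{L^2}\lesssim\Upsilon(u^a)\|\p_x^jw\|_{L^2}+N^8\sum_{j'<j}\|\p_x^{j'}w\|_{L^2}+N^4\|w\|_{H^2}^2 . \]
By \eqref{linid}, $y=(\sum_jN^{-20j}\|\p_x^jw\|_{L^2}^2)^{1/2}$ satisfies $y'\le C(1+\Upsilon(u^a))y+C\|f\|_{H^2}$. Gronwall's inequality and a continuity argument finish the proof.
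\end{proof}

\section{Proof of existence, uniqueness, continuity}\label{sec:wp}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
Let $\phi_0\ne0$. Choose $R\ge1$ with $\|\phi_0\|_{H^{1/4}}<R$ and $\|\phi_0\|_{L^2}>1/R$, and let $\rho>0$ be small in terms of $R$. Take $\psi$ as in Lemma~\ref{lem:lin} with $\|\phi_0-\psi\|_{H^{1/4}}<\rho/(4C_R)$. For $u=\psi+v$ the equation becomes
\[ Lv-\cB_\psi v=i\psi''+\p_xF(\psi)+\mathcal N(v),\qquad v(0)=\phi-\psi, \]
where $\mathcal N$ collects the terms that are quadratic or cubic in $v$. For small $T$ we have $\|\psi\|_{X_T}\le2R$. By \eqref{tri1}, $\mathcal N:X_T\to L^2_TH^{-1/4}$ then has Lipschitz constant $O(R\rho)$ on the ball $\|v\|_{X_T}\le\rho$. The other source terms have norm $O_\psi(T^{1/2})$. Hence, for small $T$, Lemma~\ref{lem:lin} gives a contraction on this ball whenever $\|\phi-\psi\|_{H^{1/4}}<\rho/(4C_R)$. The contraction is polynomial in $(\phi,v)$, so its fixed point is real analytic in $\phi$.

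If $u\in X_T$ is any solution with datum $\phi_0$, then $\|u-\psi\|_{X_{T'}}\to\|\phi_0-\psi\|_{H^{1/4}}$ as $T'\to0$. So $u$ agrees with the fixed point for a short time. Solutions in $X_T$ also satisfy \eqref{L2law}: we have $\frac d{dt}\|u\|_{L^2}^2=2\re\langle\p_xF(u),u\rangle$, and the formula for this pairing extends by density to the algebra $H^{3/4}$. Thus the zero datum has only the zero solution. Uniqueness in $X_T$ follows by continuation. A solution in $C([0,T];H^{3/4})$ lies in $X_T$, again by the algebra property. This proves (ii).

The local solution belongs to $H^{3/4}$ at almost every time. From each such time on, it agrees by (ii) with the solution of Theorem~\ref{thm:KT}. This proves (i).

A nonzero solution never vanishes, since $\frac d{dt}\|u\|_{L^2}^2\ge-\Upsilon(u)\|u\|_{L^2}^2$ for $t>0$. Its orbit over $[0,T]$ is therefore covered by finitely many of the above balls of data, and composing the local solution maps gives analyticity away from the origin. By Theorem~\ref{thm:KT} and (ii), smooth data have solutions that are smooth up to $t=0$. So Proposition~\ref{prop:small} extends by density to all small data. Iterating it on unit intervals proves continuity at the origin.
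\end{proof}

\section{Proof of Theorem~\ref{thm:ill}}\label{sec:ill}

Fix $0<s<1/4$. Choose $0<\delta<1/20$ with $s<\frac14-2\delta$, and put $\epsilon=\delta/10$ and $T_N=N^{-1}\log^2N$. The following proposition is one step of the cascade.

\begin{prop}\label{prop:step}
Let $\fm\in\mathbf C\setminus\{0\}$, $M>0$ and $B\ge2$. There are $q\in\mathbf N$, $B'\ge1$ and $n\ge300$ such that the following holds for all large $N\in q\mathbf N$. Let $\psi,\tilde\psi$ be trigonometric polynomials with mean $\fm$ and degree at most $N^\epsilon$, such that
\[ \|\psi\|_{L^2}\le M,\qquad\|\psi\|_{L^\infty}^2\le B'\log N,\qquad\|\psi-\tilde\psi\|_{L^\infty}\le N^{-200}. \]
Then there are trigonometric polynomials $\phi,\tilde\phi$ with mean $\fm$ and degree at most $N^2$ such that:
\begin{enumerate}
\item[(i)] $\|\phi\|_{L^\infty}^2\le9B'\log N$ and $\|\phi-\tilde\phi\|_{L^\infty}\le N^{-B}$.
\item[(ii)] Every smooth solution with $\|u(0)-\phi\|_{H^2}\le N^{-2n}$ satisfies
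\[ \|u(T_N)-\psi\|_{H^2}\le N^{-n},\qquad\sup_{0\le t\le T_N}\|u(t)-\psi\|_{H^s}\le N^{-\delta}. \]
The same holds with $\tilde\phi,\tilde\psi$ in place of $\phi,\psi$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:ill}, assuming Proposition~\ref{prop:step}]
Let $\psi_0$ be a trigonometric polynomial with mean $\fm\ne0$; such functions are dense in $H^s$. Take an integer $d\ge2/\epsilon$, and apply the proposition with $M=\|\psi_0\|_{L^2}+1$ and $B=200d$. Let $N_0\in q\mathbf N$ be large, $N_{j+1}=N_j^d$ and $\tilde\psi_0=\psi_0+N_0^{-200}e^{ix}$. Define $(\psi_{j+1},\tilde\psi_{j+1})$ to be the pair produced from $(\psi_j,\tilde\psi_j)$ with $N=N_j$. By (ii), $\|\psi_{j+1}-\psi_j\|_{H^s}\le N_j^{-\delta}$. Together with (i), this shows that the hypotheses hold at every step. Both sequences converge in $H^s$, and by (i) they have the same limit $\phi$. Since $\|\phi-\psi_0\|_{H^s}\le\sum_jN_j^{-\delta}$, the data obtained in this way are dense.

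Put $t_j=\sum_{i\ge j}T_{N_i}$, so that $t_j\downarrow0$. Let $u^J$ be the smooth solution on $[t_J,\infty)$ with $u^J(t_J)=\psi_J$. Since $N_{j+1}^{-n}\le N_j^{-2n}$, downward induction on $j<J$ gives
\begin{equation}\label{chain}
\|u^J(t_j)-\psi_j\|_{H^2}\le N_j^{-n},\qquad\sup_{t_{j+1}\le t\le t_j}\|u^J(t)-\psi_j\|_{H^s}\le N_j^{-\delta}.
\end{equation}
Along a subsequence, $u^J(t_j)$ converges in $H^1$ for every $j$. By Theorem~\ref{thm:KT}, $u^J$ then converges in $H^1$, locally uniformly on $(0,\infty)$, to a smooth solution $u$. This solution satisfies \eqref{chain} for all $j$. Hence $u(t)\to\phi$ in $H^s$ as $t\to0$, and \eqref{L2law} follows by letting the initial time tend to $0$. The second bound in \eqref{chain} is uniform in $J$, so $u^J(\cdot+t_J)\to u$ in $C([0,T];H^s)$.

We construct $\tilde u$ from the $\tilde\psi_j$ in the same way. As $n\ge300$, \eqref{chain} with $j=0$ gives $u(t_0)\ne\tilde u(t_0)$. By uniqueness for smooth solutions, $u(t)\ne\tilde u(t)$ for $0<t\le t_0$.
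\end{proof}

\section{Approximate solutions}\label{sec:wkb}

We now prove Proposition~\ref{prop:step}. It suffices to take an arbitrary sequence $N\to\infty$, with admissible pairs $(\psi,\tilde\psi)$ depending on $N$, and to prove the conclusion for its large terms. All objects below are thus families indexed by $N$. We write $a\lessapprox b$ if $a\le C_{\epsilon'}N^{\epsilon'}b$ for every $\epsilon'>0$. The integer $q$ will be large in terms of $\alpha,\beta,\fm,M$ only. Put
\begin{gather*}
\theta=\tfrac12-2\delta,\qquad\ell=N^{-\theta},\qquad\kappa=\lfloor N^{\frac12+\delta}\rfloor,\qquad K=N/q,\qquad\Lambda=B'\log N,\\
\tau=Nt,\qquad\tau_1=\log^2N,\qquad y=x-2\tau,\qquad Z=\p_\tau+2\p_x .
\end{gather*}
Let $\varrho=|\psi|^2$ and let $\mu$ be its mean. Then $|\fm|^2\le\mu\le M^2$.

\subsection{Harmonics and profiles}

To a \emph{harmonic} $\la=(p,p',m)\in\Z^3$ we attach
\begin{gather*}
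\xi=pK+m\kappa,\qquad\omega=p'K^2+m(2N\kappa+\kappa^2),\qquad e_\la=e^{i(\xi x-\omega t)},\qquad\nu=\xi/N,\\
\Delta=\frac{\xi^2-\omega}N=\frac{(p^2-p')K^2+2m(p-q)K\kappa+(m^2-m)\kappa^2}{N},
\end{gather*}
and $\mathcal D_\la=\p_\tau+2\nu\p_x-iN^{-1}\p_x^2$. Only a finite set of harmonics, independent of $N$, will occur. For large $N$ they are of three kinds.
\begin{itemize}
\item \emph{Resonant} ($\Delta=0$): $\la=(p,p^2,0)$, or $\la=\la_*:=(q,q^2,1)$.
\item \emph{Strongly non-resonant}: $p'\ne p^2$. Then $|\Delta|\sim N$.
\item \emph{Weakly non-resonant}: all others. Then $|\Delta|\sim\kappa$ if $p\ne q$, while $|\Delta|\sim N^{2\delta}$ and $|\nu-1|\lesssim\kappa/N$ if $p=q$.
\end{itemize}
The identity
\begin{equation}\label{fourwave}
(x_1-x_2+x_3)^2-x_1^2+x_2^2-x_3^2=2(x_1-x_2)(x_3-x_2)
\end{equation}
shows that if $\la',\la'',\la'''$ and $\la'-\la''+\la'''$ are all resonant, then $\la''\in\{\la',\la'''\}$.

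The pump will have harmonic $\la_*$. The signal ($j=1$) and the auxiliary waves ($2\le j\le5$) will have harmonics $\la_j=(p_j,p_j^2,0)$, where
\[ (p_1,\dots,p_5)=(q,\ q+1,\ 4q+2,\ 3q+1,\ 3q+2),\qquad\nu_j=p_j/q . \]
For large $q$ and integers $|n_j|\le4$, comparison of the powers of $q$ gives
\begin{equation}\label{relation}
\textstyle\sum_jn_j\la_j=0\quad\Longleftrightarrow\quad(n_j)\in\Z\,(1,1,1,-1,-1).
\end{equation}

A \emph{profile} is a finite formal sum $f=\sum f_\la(\tau,x)e_\la$ with smooth coefficients on $[-\varsigma,\tau_1]\times\T$. Here $\varsigma\in(0,1]$ is independent of $N$ and will be halved finitely many times. Let $c_0=\gamma|\fm|^2/q$. For $\mathsf p\in\{1,\infty\}$ we say that $f\in S^b_{\mathsf p}$ if, for all $i,j\ge0$ and all $\la$,
\begin{equation}\label{class}
\|Z^i\p_x^jf_\la(\tau)\|_{L^{\mathsf p}}\lessapprox N^{-b+\epsilon i}\,\ell^{1/\mathsf p}\big(\ell^{-j}e^{-c_0\tau}+\mathbf 1_{\{\la=0\}}N^{\epsilon j}\big).
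\end{equation}
The class $S^b_W$ is defined like $S^b_1$, with an extra factor $W(\tau)$ on the right; the increasing weight $W\le1$ is given in \eqref{W}. For $\bullet\in\{1,\infty,W\}$ we have
\[ S^b_W\subset S^b_1\subset S^b_\infty\subset S_1^{b-\theta},\qquad S^a_\infty\cdot S^b_\bullet\subset S^{a+b}_\bullet . \]
The classes are preserved when $A$ is applied to the coefficients, because
\[ \|Hf\|_{L^{\mathsf p}}\lesssim\log N\,\|f\|_{L^{\mathsf p}}+N^{-1}\|f'\|_{L^{\mathsf p}}. \]
By the choice of parameters, each of the operators
\begin{equation}\label{gain}
N^{-1}\p_x^2,\quad\kappa N^{-1}\p_x,\qquad\text{and}\qquad\Delta^{-1},\quad\Delta^{-1}\mathcal D_\la\quad(\la\text{ non-resonant})
\end{equation}
raises $b$ by at least $\delta$.

We let $A$ act on a profile by applying $A$ to $f_\la$ if $\xi=0$, and by multiplying $f_\la$ by $\hat A(\xi)$ otherwise. This defines $F(U)$ for a profile $U$, and we set
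\begin{equation}\label{P}
\cP(U)_\la=(\mathcal D_\la+i\Delta)U_\la-(i\nu+N^{-1}\p_x)F(U)_\la .
\end{equation}
If $\xi\ne0$, then $|\xi|\ge\kappa\gtrsim N^{3\delta}\ell^{-1}$. Hence, when $U\in S^0_\infty$ is regarded as a function of $(t,x)\in[0,T_N]\times\T$, the formal and the true action of $A$ differ by $O(N^{-\infty})$, and
\begin{equation}\label{realize}
LU-\p_xF(U)=N\cP(U)+O(N^{-\infty})
\end{equation}
in every Sobolev norm.

Errors are measured in the classes $\cR^b_\bullet$. We say that $R\in\cR^b_\bullet$ if $\sum\langle\Delta\rangle^{-1}R_\la e_\la\in S^b_\bullet$ and $R_0(\tau)$ has mean zero for each $\tau$.

\subsection{The pump and the linearized equation}

Fix $\chi\in C_0^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$; we regard $\chi(y/\ell)$ as a function of $y\in\T$. Define
\begin{align*}
r&=\Lambda\chi(y/\ell)^2\exp\Big(-2\gamma\int_0^\tau\varrho(y+2\tau')\,d\tau'\Big),\\
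w&=\Lambda^{1/2}\chi(y/\ell)\exp\Big(i\int_0^\tau[A(\varrho+r)+z\varrho](\tau',y+2\tau')\,d\tau'\Big),
\end{align*}
and $u_\circ=\psi+we_{\la_*}$. Then $|w|^2=r$, $\psi\in S^0_\infty$ and $we_{\la_*}\in S^0_1$. The weight is
\begin{equation}\label{W}
W(\tau)=\exp\Big(-\gamma\int_\tau^\infty r(\tau',2\tau')\,d\tau'\Big),\qquad-\log W(\tau)\sim\Lambda e^{-2\gamma\mu\tau}=e^{-2\gamma\mu(\tau-\tau_*)},
\end{equation}
where $\tau_*=(2\gamma\mu)^{-1}\log\Lambda$. We fix $B'$ so large that
\begin{equation}\label{Wsmall}
W(1)\le N^{-B}.
\end{equation}

For resonant $\la\ne0$ let
\[ \mathcal T_\la=\p_\tau+\tfrac{2p}q\p_x-\Gamma_\la,\qquad\Gamma_\la=\tfrac{ip}q\big[A(\varrho+r)+\hat A(\xi)\varrho+\hat A(\xi-N-\kappa)r\big], \]
where the last term is omitted if $\la=\la_*$. Thus $\mathcal T_{\la_*}w=0$. The harmonics of $F(u_\circ)$ other than $0$ and $\la_*$ are strongly non-resonant, so \eqref{gain} gives
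\begin{equation}\label{baseres}
\cP(u_\circ)\in\cR_1^\delta .
\end{equation}

For $\tau'\le\tau$ let $\Pi_\la(\tau,\tau',x)$ be the exponential of the integral of $\Gamma_\la$ over $[\tau',\tau]$, taken along the characteristic of $\mathcal T_\la$ through $(\tau,x)$. We claim that
\begin{equation}\label{prop}
\begin{gathered}
|\Pi_\la|\sim e^{-\gamma\mu|p/q|(\tau-\tau')}\qquad(\la\ne\la_1),\\
e^{-\gamma\mu(\tau-\tau')}\lesssim|\Pi_{\la_1}|\lesssim e^{-\gamma\mu(\tau-\tau')}\,W(\tau)/W(\tau'),
\end{gathered}
\end{equation}
and that the last bound is two-sided for $|y|\le\ell$. Indeed, $A(\varrho+r)$ is real. The term containing $\hat A(\xi)\varrho$ has real part $-\gamma|p/q|\varrho$, whose integral is $-\gamma\mu|p/q|(\tau-\tau')+O(1)$. If $p\ne q$, the characteristic crosses the support of $r$ transversally, and the integral of $r$ is $\lessapprox\ell$. If $\la=\la_1$, the last term has real part $+\gamma r$, and
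\[ r(\tau,y+2\tau)=\chi(y/\ell)^2\,r(\tau,2\tau)\,(1+O(\ell\Lambda)). \]
This proves the claim. For large $N$, the constants in \eqref{W} and \eqref{prop} depend only on $\gamma,\fm,M$.

Let $\cL$ and $F'$ be the real derivatives of $\cP$ and $F$ at $u_\circ$. Suppose that $\la\ne0$ is resonant and $fe_\la\in S^b_\bullet$. By \eqref{fourwave}, the only resonant harmonics in $F'(fe_\la)$ are $\la$ and, if $\la=\la_*$, also $0$. The latter enters \eqref{P} only through $N^{-1}\p_x$. Computing the coefficient of $e_\la$ and using \eqref{gain}, we obtain
\begin{equation}\label{Ldiag}
\cL(fe_\la)-\big(\mathcal T_\la f-\mathbf 1_{\{\la=\la_*\}}2iwA\re(\bar wf)\big)e_\la\in\cR^{b+\delta}_\bullet .
\end{equation}

\begin{lem}\label{lem:param}
There is a real-linear operator $\cE$ such that, for all $b$ and $\bullet\in\{1,\infty\}$,
\[ \cE:\cR^b_\bullet\to S^b_\bullet,\qquad\cL\cE-1:\cR^b_\bullet\to\cR_\bullet^{b+\delta},\qquad(\cE R)_0(\tau_1)=0 . \]
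There is also an operator $\cE'$ with the first two properties for $\bullet=W$. Both $(\cE R)_0$ and $(\cE'R)_0$ have mean zero. If $R$ is defined for $\tau\ge-\varsigma$, these statements hold for $\tau\ge-\varsigma/2$.
\end{lem}

\begin{proof}
Let $\chi_0(\tau)$ be a smooth cutoff that vanishes for $\tau\le-3\varsigma/4$ and equals $1$ for $\tau\ge-\varsigma/2$. We construct $v=\cE R$ or $v=\cE'R$ in three steps.

\smallskip\noindent\textbf{Non-resonant harmonics.} Set $v_\la=R_\la/(i\Delta)$.

\smallskip\noindent\textbf{The zero harmonic.} Set $v_0=\int_{-\infty}^\tau\chi_0R_0\,d\tau'$. Since $Z$ commutes with this integral, $\tau_1\lessapprox1$ and $W$ is increasing, \eqref{class} holds for $j=0$. It follows for all $j$ by induction, from the identity $2\p_xv_0=Zv_0-\chi_0R_0$. For $\cE$ we also subtract the function $v_0(\tau_1,\cdot)$, which lies in the same class because $e^{-c_0\tau_1}=O(N^{-\infty})$.

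\smallskip\noindent\textbf{The other resonant harmonics.} Let $v'\in S^b_\bullet$ be the profile defined so far, and put $f_\la=R_\la+i\nu(F'v')_\la$. For $\la\ne\la_*$ we solve $\mathcal T_\la v_\la=\chi_0f_\la$ by
\[ v_\la(\tau,x)=\int_0^\infty\Pi_\la(\tau,\tau-\tau',x)\,(\chi_0f_\la)\big(\tau-\tau',x-\tfrac{2p}q\tau'\big)\,d\tau' . \]
We may apply $Z^i\p_x^j$ under the integral, and $|Z^i\p_x^j\Gamma_\la|\lessapprox N^{\epsilon i}\ell^{-j}$. So \eqref{prop} gives \eqref{class}, except when $\la=\la_1$ and $\bullet\ne W$.

For this reason, in the definition of $\cE$ we solve $\mathcal T_{\la_1}v_{\la_1}=f_{\la_1}$ with $v_{\la_1}(\tau_*)=0$ instead. Forward from $\tau_*$ we have $W\sim1$. Backward from $\tau_*$ we lose at most a power of $e^{\tau_*}$, which is $\lessapprox1$. This bounds the $x$-derivatives, and the $Z$-derivatives are read off from the equation.

For $\la=\la_*$ we solve $\mathcal T_{\la_*}v_{\la_*}=2iwA\rho+\chi_0f_{\la_*}$, with $\rho=\re(\bar wv_{\la_*})$. Since $A\rho$ is real, $\rho$ satisfies the closed equation
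\[ Z\rho+2\gamma\varrho\rho=\chi_0\re(\bar wf_{\la_*}). \]
So we find first $\rho$ and then $v_{\la_*}$ by forward integration as above.

\smallskip
By \eqref{gain} and \eqref{Ldiag}, $\cL v-R\in\cR_\bullet^{b+\delta}$ where $\chi_0=1$.
\end{proof}

\subsection{Iteration}

For functions of $x$ alone, we write $g\in\cC^b$ if $\|\p_x^jg\|_{L^\infty}\lessapprox N^{-b+\epsilon j}$ for all $j$. Let $g\in\cC^0$; it will serve as a control. Let $a_1$ solve
\[ \mathcal T_{\la_1}a_1=0,\qquad a_1(0,x)=W(0)\chi(\Lambda^3x/\ell). \]
With $\chi_0$ as above for $\varsigma=1$, put
\[ b_j=\exp\int_0^\infty(\chi_0\Gamma_{\la_j})(\tau-\tau',x-2\nu_j\tau')\,d\tau'\qquad(2\le j\le5), \]
and set $a_2=g(x-2\nu_2\tau)b_2$ and $a_j=b_j$ for $j=3,4,5$. Then $\mathcal T_{\la_j}a_j=0$ for $\tau\ge-1/2$. By \eqref{prop}, $a_1e_{\la_1}\in S^0_W$, and $a_je_{\la_j}\in S^0_\infty$ for $j\ge2$.

For real parameters $|\eta_j|\lesssim N^{-1}$ define
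\begin{align*}
u^{(0)}&=u_\circ+\sum_{j=2}^5\eta_ja_je_{\la_j},&u^{(i+1)}&=u^{(i)}-\cE\cP(u^{(i)}),\\
v^{(0)}&=\eta_1a_1e_{\la_1},&v^{(i+1)}&=v^{(i)}-\cE'\big(\cP(u^{(i)}+v^{(i)})-\cP(u^{(i)})\big).
\end{align*}

\begin{lem}\label{lem:iter}
For each $i$ we have $u^{(i)}-u_\circ\in S_1^\delta$, $v^{(i)}\in S_W^\delta$, $u^{(i)}_0(\tau_1)=\psi$, and
\[ \cP(u^{(i)})\in\cR_1^{(i+1)\delta},\qquad\cP(u^{(i)}+v^{(i)})-\cP(u^{(i)})\in\cR_W^{(i+1)\delta}. \]
\end{lem}

\begin{proof}
For $i=0$ use \eqref{baseres} and \eqref{Ldiag}. At step $i$ the corrections $\dot u$, $\dot v$ lie in $S_1^{(i+1)\delta}$ and $S_W^{(i+1)\delta}$. By Lemma~\ref{lem:param}, $\cL\dot u$ and $\cL\dot v$ cancel the old errors up to order $(i+2)\delta$. Every other new term is cubic, and contains a correction together with another factor in $S^\delta_1$. In the second error, each term contains $v^{(i)}$ or $\dot v$, and so carries the weight $W$.
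\end{proof}

We stop after a fixed number $i_0\ge20/\delta$ of steps, call the results $u$ and $v$, and put
\[ U=u+v,\qquad U^{(0)}=u^{(0)}+v^{(0)}. \]
These are polynomials in $\eta$ whose degree is independent of $N$. Lagrange interpolation on a grid of size $N^{-1}$ shows that the coefficient of a monomial of degree $d$ lies in $S_W^{-d}$ for $v$, and in $\cR_1^{20-d}$ for $\cP(U)$. By construction, the coefficient of $\prod\eta_j^{d_j}$ contains only harmonics
\begin{equation}\label{charges}
\textstyle\sum_jn_j\la_j+m\la_*,\qquad|n_j|\le d_j,\quad n_j\equiv d_j\pmod2 .
\end{equation}

For $I\subset\{1,\dots,5\}$, let $f^I$ be the coefficient of $\prod_{j\in I}\eta_j$ in a polynomial $f$. Write $[f]$ when $I=\{1,\dots,5\}$. In statements about $f^I$, the omitted subscript of $S$ or $\cR$ is $W$ if $1\in I$, and $\infty$ otherwise. Put $d_I=1$ if $|I\setminus\{1\}|\ge2$, and $d_I=0$ otherwise.

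\begin{lem}\label{lem:struct}
We have $(U-U^{(0)})^I\in S^\delta$ and $U^I\in S^{d_I}$. If $\la$ is strongly non-resonant, then $U^I_\la e_\la\in S^1$. If it is not, then $F(U)^I_\la e_\la\in S^{d_I}$.
\end{lem}

\begin{proof}
Call $(p,p',m)$ \emph{$I$-allowed} if $p'=p^2$ and either $I\subset\{1\}$ and $p\in\{0,q\}$, or $I\setminus\{1\}=\{j\}$ and $p=p_j$. If $d_I=1$, no harmonic is allowed.

Consider a cubic term whose factors have allowed harmonics for three disjoint sets with union $I$. We claim that its harmonic is $I$-allowed or strongly non-resonant. Indeed, if it satisfies $p'=p^2$, then by \eqref{fourwave} the conjugated factor has the same $p$ as one of the others. By disjointness both of their sets lie in $\{1\}$, and the product has the $p$ of the remaining factor.

Call a profile an \emph{$I$-correction} if it is the sum of an element of $S^1$ and an element of $S^\delta$ that has only $I$-allowed harmonics. Define \emph{$I$-errors} in the same way, with $\cR$ in place of $S$. Note that a strongly non-resonant term in $S^0$ belongs to $\cR^1$.

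The initial error $\cP(U^{(0)})^I$ lies in $\cR^\delta$. For $|I|\le1$ this is \eqref{baseres} and \eqref{Ldiag}. For $|I|\ge2$ it lies in $S^0$ and has no resonant harmonic, by \eqref{fourwave}. By the claim, it is an $I$-error.

The claim also shows that $\cE$ and $\cE'$ preserve the property of having only $I$-allowed harmonics. Hence they map $I$-errors to $I$-corrections, and $\cL\cE-1$, $\cL\cE'-1$ map $I$-errors to $I$-errors. The remaining cubic terms created in a step contain a correction, so they too are $I$-errors. By induction, $(U-U^{(0)})^I$ is an $I$-correction. All the assertions follow from this and the claim.
\end{proof}

\section{Control of the low frequencies}\label{sec:control}

At $\tau=\tau_1$ all nonzero harmonics are $O(N^{-\infty})$, so $u$ and $U$ differ essentially by $v_0(\tau_1)$. Its main term will come from
\[ \Theta_1g:=[U_0](\tau_1), \]
which is real-linear in $g$. In this section $F=F(U)$, and $f_1\equiv f_2$ means
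\[ \sup_{0\le\tau\le\tau_1}\|f_1-f_2\|_{L^1}\lessapprox\ell N^{-1-\delta}. \]
Terms in $S_1^{1+\delta}$ are negligible in this sense, and so are the errors $\cP(U)^I$ wherever they occur below.

\subsection{The six-wave interaction}

\begin{lem}\label{lem:six}
There is a constant $\fc=\fc(q,\alpha,\beta)$, tending to $-i\gamma\bar z$ as $q\to\infty$, with the following property. Put
\[ Y=\frac{\fc}N\int_0^{\tau_1}a_1a_2a_3\bar a_4\bar a_5\,d\tau . \]
Then $N\Theta_1g=\p_xJ$, where, for some real function $\Xi(x)$,
\begin{equation}\label{system}
J\equiv Y+\psi(A+\bar z)\Xi,\qquad\p_x\Xi\equiv\im(\bar\psi J).
\end{equation}
\end{lem}

The term $Y$ is the direct effect of the resonance. The term containing $\Xi$ has the same size; it arises because the resonance also changes the intensities of the high-frequency waves.

\begin{proof}
\textbf{Consequences of the equation.} From \eqref{P}, \eqref{gain} and Lemma~\ref{lem:struct} we obtain, up to the errors $\cP(U)^I$:
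\begin{enumerate}
\item[(a)] if $\la$ is strongly non-resonant, $U^I_\la-\nu\Delta^{-1}F^I_\la\in S^{1+\delta}$;
\item[(b)] if $\la$ is weakly non-resonant, $U^I_\la\in S^{d_I+\delta}$;
\item[(c)] if $\la\ne0$ is resonant, $(\p_\tau+2\nu\p_x)U^I_\la-i\nu F^I_\la\in S^{d_I+\delta}$.
\end{enumerate}
By \eqref{relation} and \eqref{charges}, $U^I_0=0$ for $1\le|I|\le4$. For $|I|=5$ we integrate
\[ \p_\tau[U_0]=iN^{-1}\p_x^2[U_0]+N^{-1}\p_x[F_0]+[\cP(U)_0] \]
from $\tau=0$. Here $[U_0],[F_0]\in S^1_W$ and $W(0)\le N^{-2}$. Substituting repeatedly in the first term on the right, with a gain each time, we get $\|\p_x^j[U_0]\|_{L^1}\lessapprox\ell^{-j}N^{-2}$ for $\tau\ge0$. In particular $[U_0]\equiv0$ and $\p_x[U_0]\equiv0$. Since $[U_0](0)$ has mean zero and $N[U_0](0)\equiv0$, it follows that
\begin{equation}\label{J}
N\Theta_1g=\p_xJ,\qquad J\equiv\int_0^{\tau_1}[F_0]\,d\tau .
\end{equation}

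\noindent\textbf{Computation of $[F_0]$.} Each term of $[F_0]$ has three factors, whose index sets partition $\{1,\dots,5\}$. At least one of the sets, say $I$, has $d_I=1$, and the corresponding factor $U^I_\la$ lies in $S^1$. Therefore we may replace $U$ by $U^{(0)}$ in the other two factors. If $\la$ is zero or weakly non-resonant, the term is negligible.

Suppose that $\la\ne0$ is resonant. By \eqref{fourwave}, one factor is $\psi$ and the other two have the same harmonic $\la\in\{\la_*,\la_1,\dots,\la_5\}$. All these harmonics have $\xi>0$. So such terms add up to $\psi(A+\bar z)\mathcal X$, modulo negligible ones, where
\[ \mathcal X=\sum_{\la\ne0\text{ resonant}}[\,|U_\la|^2\,]. \]
The other resonant harmonics that we have included in $\mathcal X$ are negligible, since they do not occur in $U^{(0)}$.

Suppose that $\la$ is strongly non-resonant. By (a) we may replace $U^I_\la$ with $\nu\Delta^{-1}F(U^{(0)})^I_\la$. The term then vanishes unless $|I|=3$ and the other two sets are singletons. By \eqref{relation}, the conjugated waves must be $a_4$ and $a_5$. Such terms add up to $\fc N^{-1}a_1a_2a_3\bar a_4\bar a_5$ with a constant $\fc$. Thus
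\begin{equation}\label{F0}
[F_0]\equiv\fc N^{-1}a_1a_2a_3\bar a_4\bar a_5+\psi(A+\bar z)\mathcal X .
\end{equation}

To evaluate $\fc$, put
\begin{gather*}
c(x_1,x_2,x_3)=\hat A(x_1-x_2)+\hat A(x_3-x_2),\\
\varpi(x_1,x_2,x_3)=\frac{(x_1-x_2+x_3)\,c(x_1,x_2,x_3)}{2(x_1-x_2)(x_3-x_2)} .
\end{gather*}
By \eqref{fourwave}, the wave forced by $a_i\bar a_ma_j$ has coefficient $N^{-1}\varpi(\nu_i,\nu_m,\nu_j)$. Let $l$ run over $\{1,2,3\}$ with complement $\{i,j\}$, and let $m$ run over $\{4,5\}$ with complement $\{m'\}$. Then
\begin{align*}
\fc={}&\sum_{l,m}\varpi(\nu_i,\nu_m,\nu_j)\,c(\nu_i-\nu_m+\nu_j,\nu_{m'},\nu_l)\\
&+\sum_l\overline{\varpi(\nu_4,\nu_l,\nu_5)}\,c(\nu_i,\nu_4-\nu_l+\nu_5,\nu_j).
\end{align*}
As $q\to\infty$, $(\nu_j)\to(1,1,4,3,3)$. At this point no denominator and no argument of $\hat A$ vanishes, and the nine terms are as follows.
\[
\begin{array}{l|l|c|c}
\text{first factor}&\text{second factor}&\text{number}&\text{total}\\\hline
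\varpi(1,3,1)=-\bar z/4&c(-1,3,4)=2\alpha&2&-\alpha\bar z\\
\varpi(1,3,4)=-\alpha&c(2,3,1)=2\bar z&4&-8\alpha\bar z\\
\overline{\varpi(3,1,3)}=5\bar z/4&c(1,5,4)=2\bar z&2&5\bar z^2\\
\overline{\varpi(3,4,3)}=2z&c(1,2,1)=2\bar z&1&4z\bar z
\end{array}
\]
Their sum is $\bar z(-9\alpha+5\bar z+4z)=-i\gamma\bar z$.

\smallskip\noindent\textbf{An equation for $\mathcal X$.} The profile $\bar UF=|U|^2A(|U|^2)$ is real, so
\[ \sum_\la\im[\bar U_\la F_\la]=0,\qquad\text{where}\quad[\bar U_\la F_\la]=\sum_I\overline{U^I_\la}F^{I^c}_\la . \]
Note that $d_I+d_{I^c}\ge1$. Strongly non-resonant $\la$ give negligible contributions by (a), because $\nu\Delta^{-1}[|F_\la|^2]$ is real. Weakly non-resonant $\la$ do so by (b) and Lemma~\ref{lem:struct}. The harmonic $0$ contributes $\im(\bar\psi[F_0])$, up to negligible terms. For resonant $\la\ne0$, (c) gives $-2\im[\bar U_\la F_\la]\equiv(\nu^{-1}\p_\tau+2\p_x)[|U_\la|^2]$. Hence
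\[ \p_\tau\sum_{\la\ne0\text{ resonant}}\nu^{-1}[\,|U_\la|^2\,]+2\p_x\mathcal X\equiv2\im(\bar\psi[F_0]). \]
Integrate over $[0,\tau_1]$. The boundary terms are negligible, by \eqref{Wsmall} at $0$ and by the exponential decay at $\tau_1$. With $\Xi=\int_0^{\tau_1}\mathcal X\,d\tau$, this and \eqref{J}, \eqref{F0} prove \eqref{system}.
\end{proof}

\subsection{Choice of the control}

Let $\cC^b_0$ consist of the elements of $\cC^b$ with mean zero.

\begin{lem}\label{lem:control}
Let $q$ be large in terms of $\alpha,\beta,\fm,M$. For every $h\in\cC_0^{2+\theta}$ there is $g\in\cC^0$ such that $\Theta_1g-h\in\cC_0^{2+\theta+\delta/2}$.
\end{lem}

\begin{proof}
\textbf{Reduction to prescribing $Y$.} Since $\fm\ne0$, there is a real constant $c$ such that $J_*=N\p_x^{-1}h+ic\,\fm$ satisfies $\int\im(\bar\psi J_*)\,dx=0$. Put
\[ \Xi_*=\p_x^{-1}\im(\bar\psi J_*),\qquad Y_*=J_*-\psi(A+\bar z)\Xi_* . \]
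These three functions lie in $\cC^{1+\theta}$. Suppose that we have found $g\in\cC^0$ with $Y\equiv Y_*$. Then \eqref{system} gives $(\p_x+\gamma\varrho)(\Xi-\Xi_*)\equiv0$. On $\T$ the inverse of $\p_x+\gamma\varrho$ is bounded from $L^1$ to $L^\infty$, uniformly in $N$. Hence $J\equiv J_*$, and the $k$th Fourier coefficient of $\Theta_1g-h$ is $\lessapprox|k|N^{-2-\theta-\delta}$. Moreover $\Theta_1g-h\in\cC^1$, so its part with $|k|>N^{\epsilon+\epsilon'}$ is $O(N^{-\infty})$ in every Sobolev norm, for any $\epsilon'>0$. Therefore $\Theta_1g-h\in\cC_0^{2+\theta+\delta-2\epsilon}$, which suffices.

\smallskip\noindent\textbf{A formula for $Y$.} Let $b=b_2b_3\bar b_4\bar b_5$. Both $Zb_j$ and $(\p_\tau+2\nu_j\p_x)b_j$ are $\lessapprox N^\epsilon$, and $\nu_j\ne1$. So $|\p_\tau b|\lessapprox N^\epsilon$. Also $|Za_1|\lessapprox N^\epsilon$, and $a_1$ is supported in $|y|\le\ell$. Take a cutoff $\chi_1\in C_0^\infty((0,\tau_1);[0,1])$ that equals $1$ on $[1,\tau_1-1]$ and has uniformly bounded derivatives, and put
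\[ \Phi(\tau)=\chi_1(\tau)\,b(\tau,2\tau)\int_\T a_1(\tau,x)\,dx . \]
Inserting $\chi_1$ in the definition of $Y$ causes a negligible error, by \eqref{Wsmall} and the exponential decay. For fixed $x$, the integrand is supported within distance $\ell$ of the times $\tau\in x/2+\pi\Z$. Near each of them we use $y$ as the variable of integration and freeze the slowly varying quantities. The total error is $\lessapprox\ell^2N^{\epsilon-1}$, so
\begin{equation}\label{laps}
Y(x)\equiv\frac{\fc}{2N}\sum_{\tau\in x/2+\pi\Z}\Phi(\tau)\,g(-2\tau/q).
\end{equation}

\noindent\textbf{Solving for $g$.} We have $\int_0^{\tau_1}\|\p_x\Gamma_{\la_1}\|_{L^\infty}d\tau\lesssim\ell^{-1}\Lambda\log N$, and $a_1(\tau)$ has support of width $O(\ell\Lambda^{-3})$. So the exponent in $a_1(\tau)$ varies by $o(1)$ on this support. By \eqref{prop},
\[ |\Phi(\tau)|\sim\chi_1(\tau)\,\ell\Lambda^{-3}\,W(\tau)\,e^{-\gamma\mu(\nu_1+\dots+\nu_5)\tau}. \]
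Together with \eqref{W}, this gives $\ell\lessapprox|\Phi(\tau_*)|$ and
\begin{gather*}
|\Phi(\tau)|\le C|\Phi(\tau_*)|e^{-c|\tau-\tau_*|}\qquad(\tau\in\R),\\
|\Phi(\tau)|\ge c|\Phi(\tau_*)|\qquad(|\tau-\tau_*|\le\pi),
\end{gather*}
where $c,C>0$ are independent of $q$. We now fix $q$ so large that \eqref{relation} holds, that $\fc\ne0$, and that the term $j=0$ dominates in $\Phi_q(\tau)=\sum_{j\in\Z}\Phi(\tau+\pi qj)$, in the sense that
\[ |\Phi_q(\tau)|\ge\tfrac c2|\Phi(\tau_*)|\qquad(|\tau-\tau_*|\le\pi). \]
Choose $\zeta\in C_0^\infty((-\pi,\pi))$ with $\sum_j\zeta(\cdot+\pi j)=1$. Define the $2\pi$-periodic function $g$ by
\[ g(-2\tau/q)=\frac{2N}{\fc}\,\frac{\zeta(\tau-\tau_*)\,Y_*(2\tau)}{\Phi_q(\tau)}\qquad(|\tau-\tau_*|\le\pi q/2), \]
the right side being zero where $\zeta$ vanishes. Since $|\p_\tau^j\Phi_q|\lessapprox\ell N^{\epsilon j}$, we have $g\in\cC^0$. Grouping the terms of \eqref{laps} modulo $\pi q$, we see that its right side equals $Y_*(x)$.
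\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

\textbf{Matching the final states.} Take $\eta_1=N^{-100}$ and $\eta_2=\dots=\eta_5=N^{-20}$. Every monomial of $v$ contains $\eta_1$. By \eqref{relation} and \eqref{charges}, a monomial that occurs in $v_0$ is $\eta_1\cdots\eta_5$, or is divisible by $\eta_1^2$, or has degree at least five in $\eta_2,\dots,\eta_5$. The coefficient bound stated after Lemma~\ref{lem:iter} gives
\[ \Theta(g):=N^{180}v_0(\tau_1)=\Theta_1g+\Theta_2(g),\qquad\Theta_2(g)\in\cC_0^{14}\quad\text{for all }g\in\cC^0 . \]
The map $\Theta_2$ is a real polynomial of bounded degree. Interpolating along the line $g+tN^b\dot g$, $t\in\R$, we deduce that
\[ \Theta_2(g+\dot g)-\Theta_2(g)\in\cC_0^{14+b}\qquad(g\in\cC^0,\ \dot g\in\cC^b,\ b\ge0). \]
Let $h=N^{180}(\tilde\psi-\psi)\in\cC_0^{20}$. Suppose that $h-\Theta(g)\in\cC_0^{2+\theta+b}$ with $b\ge0$, as is the case for $g=0$. By Lemma~\ref{lem:control} and linearity there is $\dot g\in\cC^b$ with $h-\Theta(g+\dot g)\in\cC_0^{2+\theta+b+\delta/2}$.

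Now let $n\ge300$ be given. We first choose $i_0$ large, and then repeat this improvement finitely many times. Let $u^a$ and $\tilde u^a$ be the functions on $[0,T_N]\times\T$ given by the resulting profiles $u$ and $U$. By Lemma~\ref{lem:iter} and \eqref{realize}, both solve \eqref{kdnls} with an error of at most $N^{-3n}$ in $L^\infty_tH^2$, and
\begin{equation}\label{final}
\|u^a(T_N)-\psi\|_{H^2}+\|\tilde u^a(T_N)-\tilde\psi\|_{H^2}\le N^{-3n}.
\end{equation}

\noindent\textbf{The initial states.} Define $\phi$ and $\tilde\phi$ by projecting $u^a(0)$ and $\tilde u^a(0)$ to $|k|\le N^2$ and replacing their means by $\fm$. The projection changes them by $O(N^{-\infty})$. The change of the mean is $O(N^{-3n})$, by \eqref{final} and the divergence form of the equation. Since $u-u_\circ\in S^\delta_1$, we have $\|\phi\|_{L^\infty}\le2\Lambda^{1/2}+o(1)$. Since $v\in S^\delta_W$, \eqref{Wsmall} gives $\|\phi-\tilde\phi\|_{L^\infty}\le N^{-B}$. This proves (i).

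\smallskip\noindent\textbf{Passage to true solutions.} Both profiles lie in $\psi+we_{\la_*}+S_1^\delta$. Hence, for $f=u^a$ and $f=\tilde u^a$,
\begin{gather*}
\sum_k\lk^3|\hat f(t,k)|\lessapprox N^3,\qquad\|f(t)-\psi\|_{H^s}\lessapprox N^s\ell^{1/2}=N^{s-\frac14+\delta},\\
\Upsilon(f(t))\le CN\Lambda e^{-\gamma\mu Nt}+N^{1-\delta/2}.
\end{gather*}
In the last bound the main term comes from $u_\circ$ alone, so $C$ does not depend on $n$. Thus $\int_0^{T_N}\Upsilon(f)\,dt\le C\Lambda$, and the factor in Lemma~\ref{lem:stab} is at most $N^{C_*}$, with $C_*$ independent of $n$. Fix $n\ge\max(300,C_*+1)$. By that lemma, a smooth solution that starts within $N^{-2n}$ of $\phi$ in $H^2$ stays within $\frac12N^{-n}$ of $u^a$ in $H^2$. The same holds for $\tilde\phi$ and $\tilde u^a$. Together with \eqref{final} and $s-\frac14+\delta<-\delta$, this proves (ii). The proofs of Proposition~\ref{prop:step} and Theorem~\ref{thm:ill} are complete.\hfill$\square$

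\end{document}
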